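# Regularity of heat-conducting fluids with temperature-dependent viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three large-data theorems for Navier–Stokes–Fourier systems with viscous heating and temperature-dependent transport coefficients. The planar incompressible system is globally regular. In three dimensions its singular set obeys the Caffarelli–Kohn–Nirenberg bound. For the compressible system we prove Nash's conjecture in the following form: a smooth flow persists as long as density and temperature stay away from $0$ and $\infty$. The first two results assume coefficients between positive constants and a viscosity that has a limit at infinite temperature.

## 1. Introduction

Mucha and Xue [MX] start from the Navier–Stokes–Fourier system and note that only weak solutions, or regular solutions with small data, are available. They therefore study a Boussinesq model with constant coefficients, no viscous heating, and a nonnegative measure as heat source. We return to the Navier–Stokes–Fourier system itself.

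The obstacle is a feedback loop. Friction produces a heat source that is only in $L^1$, so the temperature has no a priori modulus of continuity. The momentum equation is then a system with measurable coefficients, for which there is no De Giorgi–Nash theory.

We show that the *sign* of the source breaks the loop. At every point, a bounded supersolution is nearly constant in mean at all but a bounded number of scales. At these good scales the oscillation of the velocity decays as it does for constant viscosity. The remaining scales together cost only a constant factor.

### Incompressible flow

For $d\in\{2,3\}$ consider

$$
\begin{aligned}
&\partial_tu+\operatorname{div}(u\otimes u)-\operatorname{div}S+\nabla p=f,\qquad \operatorname{div}u=0,\qquad S=2\nu(\theta)Du,\\
&\partial_t\theta+\operatorname{div}(\theta u)-\operatorname{div}(\kappa(\theta)\nabla\theta)=S:\nabla u+\mu .
\end{aligned}\tag{I}
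$$

Here $Du$ is the symmetric gradient and $\mu\ge0$ is an external heat source. Fix $\theta_*>0$ and $\Lambda\ge2$, and assume:

**(H)** The functions $\nu,\kappa:[\theta_*,\infty)\to[\Lambda^{-1},\Lambda]$ are continuous, and $\lim_{s\to\infty}\nu(s)$ exists.

This places no restriction on $\nu'$ or on the size of $\Lambda$. It covers every monotone viscosity between positive constants, including every Arrhenius law $\nu=\nu_0e^{E/\theta}$.

**Theorem A.** *Let $d=2$ and let $\nu,\kappa$ be smooth and satisfy (H). Let $f=f(x,t,\theta)$ be smooth and bounded, and let $\mu=\mu(x,t)\ge0$ be smooth. For all smooth data on $\mathbb T^2$ with $\operatorname{div}u_0=0$ and $\theta_0\ge\theta_*$, system (I) has a unique smooth solution on $\mathbb T^2\times[0,\infty)$.*

Now let $f\in L^\infty$ and let $\mu$ be any nonnegative Radon measure. Write $\theta_M=\min(\theta,M)$ and $Lw=\partial_tw+\operatorname{div}(wu)-\operatorname{div}(\kappa(\theta)\nabla w)$. A *suitable weak solution* has $\theta\ge\theta_*$ and, locally,

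$$u\in L^\infty_tL^2_x,\qquad \nabla u,\ \nabla\theta_M\in L^2,\qquad p\in L^{3/2},\qquad \theta,\ \nabla\theta,\ \theta u\in L^1 .$$

It satisfies the first line of (I) in distributions. In addition, for some measure $\mathcal D\ge0$ and all $M$,

$$
\begin{gathered}
\partial_t\tfrac{|u|^2}2+\operatorname{div}\big((\tfrac{|u|^2}2+p)u-Su\big)=f\cdot u-S:\nabla u-\mathcal D,\\
L\theta=S:\nabla u+\mathcal D+\mu,\qquad L\theta_M\ge0 .
\end{gathered}\tag{1.1}
$$

A point is *regular* if $u$ is Hölder continuous near it. When $\mu\in L^\infty$ we require the same of $\theta$.

**Theorem B.** *Assume (H) and consider a suitable weak solution in an open subset of $\mathbb R^d\times\mathbb R$.*

1. *If $d=2$, every point is regular.*
2. *If $d=3$, the singular set has zero one-dimensional parabolic Hausdorff measure.*

*Suitable weak solutions exist on $\mathbb T^d\times(0,\infty)$ for all solenoidal $u_0\in L^2$, all $\theta_0\in L^1$ with $\theta_0\ge\theta_*$, and all $\mu$ that are finite on bounded time intervals.*

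### Compressible flow

Write $\dot g=\partial_tg+u\cdot\nabla g$, and let $D^0u$ be the trace-free part of $Du$. On $\mathbb T^3$ consider

$$
\begin{gathered}
\dot\rho+\rho\operatorname{div}u=0,\qquad \rho\dot u+\nabla P=\operatorname{div}S,\qquad S=2\nu(\theta)D^0u+\zeta(\theta)(\operatorname{div}u)I,\\
\rho\dot\theta-\operatorname{div}(\kappa(\theta)\nabla\theta)=S:\nabla u-q\operatorname{div}u .
\end{gathered}\tag{C}
$$

The functions $\nu,\kappa>0$, $\zeta\ge0$ and $P=P(\rho,\theta)$ are arbitrary smooth functions of positive arguments, and $q=\theta\,\partial_\theta P$. This includes the ideal gas with Chapman–Enskog or Sutherland coefficients.

**Theorem C.** *Let $(\rho,u,\theta)$ be a smooth solution of (C) on $\mathbb T^3\times[0,T)$, with $T<\infty$ and $\rho,\theta>0$. If $\rho,\rho^{-1},\theta,\theta^{-1}$ are bounded, then the solution extends smoothly beyond $T$.*

### Previous results

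**Planar regularity.** Weak solutions of (I) were constructed in [FM, BFM]. Continuity in time of $\theta$ with values in $L^1$ was obtained recently in [BKW]. Higher regularity was known under structural restrictions on the stress, both without convection [BKM] and for classes of planar generalized Newtonian fluids [BMS]. It was also known for large initial temperature and growing viscosity [MS], and in the plane without viscous heating [WZ]. Theorem A keeps convection and viscous heating and needs only (H).

**Partial regularity.** For a related class of solutions, with bounded $\nu$ and constant $\kappa$, Consiglieri [Co] gives the dimension bounds $4/3$ for $d=2$ and $17/7$ for $d=3$. She lists boundedness of the velocity and the optimal dimension bound as open problems. Under (H), Theorem B gives an empty singular set for $d=2$ and the isothermal bound of [CKN] for $d=3$.

**Nash's conjecture.** Nash [N] proposed that flows remain smooth in the absence of gross singularities, such as infinities of temperature or density. Sun, Wang and Zhang [SWZ] proved this for constant coefficients, away from vacuum and under a restriction on the viscosities. Feireisl, Wen and Zhu [FWZ] proved it for constant coefficients using only upper bounds. For temperature-dependent coefficients, the criterion of [FNS] assumes $\nabla u\in L^\infty$. The recent Hölder estimate for $\theta$ in [CMPY] assumes $u\in L^\infty_tW^{1,s}_x$ with $s>3$. Theorem C assumes nothing about $u$.

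**Scope.** We do not treat regularity at physical boundaries, unbounded forces such as linear buoyancy, or the planar problem without (H). Unlike [FWZ], Theorem C assumes lower bounds on $\rho$ and $\theta$.

We use the classical local theory: smooth periodic data for (I) or (C), with positive density and temperature, generate a unique smooth solution for a short time (cf. [A, V]).

**Notation.** For $z=(x,t)$ let $Q_r=Q_r(z)=B_r(x)\times(t-r^2,t)$. The mean of $g$ over $Q_r$ is $(g)_r$, and its mean over $B_r$ is $[g]_r(t)$. Suprema and infima are essential. Hölder spaces refer to the parabolic distance. By Campanato's criterion, a bound $(|g-(g)_r|)_r\le Cr^\gamma$, uniform in $z$ and small $r$, implies $g\in C^\gamma$.

## 2. Supersolutions have boundedly many bad scales

In this section

$$Lw=\partial_t(\rho w)+\operatorname{div}(\rho bw)-\operatorname{div}(a\nabla w),$$

where $\Lambda^{-1}\le\rho,a\le\Lambda$, $b\in L^3$ and $\partial_t\rho+\operatorname{div}(\rho b)=0$. Either $\rho\equiv1$, or $\rho$ and $b$ are smooth. The functions $v,w$ below are bounded and have gradients in $L^2$. The local Péclet number is

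$$\operatorname{Pe}(r)=r\,(|b|^3)_r^{1/3}.$$

If $Lw\ge0$ and $H\in C^2$ is nondecreasing, mollification gives

$$LH(w)\ge-aH''(w)|\nabla w|^2 .$$

In particular, concave nondecreasing functions of supersolutions are supersolutions, and convex nondecreasing functions of subsolutions are subsolutions.

The first lemma follows Moser [Mo]; see [NU] for solenoidal drifts. We include the proof because we control the drift at only one scale.

**Lemma 1.** *Suppose $\operatorname{Pe}(1)\le\Lambda$.*

*(a) If $v\ge0$ and $Lv\le0$ in $Q_1$, then $\sup_{Q_s}v\le C(s,\Lambda)\|v\|_{L^1(Q_{2s})}$ for $0<s\le\frac12$.*

*(b) For each $\delta>0$ there are $s,c>0$, depending only on $\delta$ and $\Lambda$, with the following property. If $w\ge0$ and $Lw\ge0$ in $Q_1$, and $|\{w\ge1\}|\ge\delta|Q_1|$, then $w\ge c$ in $Q_s$.*

*Proof.* (a) For $k\ge1$, the function $\phi=v^k$ satisfies $L(\phi^2)+2a|\nabla\phi|^2\le0$. For a cutoff $\chi$ this gives

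$$\sup_t\int\chi^2\phi^2+\iint|\nabla(\chi\phi)|^2\le C\iint\phi^2\big(|\partial_t\chi|+|\nabla\chi|^2+|b||\nabla\chi|\big).$$

Since $d\le3$, the Hölder and Sobolev inequalities yield

$$\|\phi\|_{L^{10/3}(Q_r)}\le C(R-r)^{-1}\|\phi\|_{L^3(Q_R)}\qquad(r<R\le1).$$

Iterating with $k=(10/9)^j$ gives $\sup_{Q_r}v\le C(R-r)^{-C}\|v\|_{L^3(Q_R)}$. The usual interpolation and absorption lower the exponent from $3$ to $1$.

(b) Replace $w$ by $\min(w,1)$. For small $\varepsilon$ put $v=\log\frac{1+\varepsilon}{w+\varepsilon}$ and $\ell=\log(1+1/\varepsilon)\ge1$. Then $0\le v\le\ell$ and $Lv+a|\nabla v|^2\le0$.

Centre $Q_1$ at the origin, let $\eta=1-|x|$, and let $V(t)$ be the mean of $v$ on $B_1$ for the measure $\rho\eta^2dx$. Testing with $\eta^2$ and using the continuity equation gives

$$\Big(\int\rho\eta^2\Big)V'+\int a\eta^2|\nabla v|^2\le\int\big(\rho(v-V)b-a\nabla v\big)\cdot\nabla\eta^2 .$$

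The weighted Poincaré inequality $\int\eta^2|v-V|^2\le C\int\eta^2|\nabla v|^2$ then implies

$$V'+c\int\eta^2|v-V|^2\le C\big(1+\|b(t)\|_{L^2(B_1)}^2\big).\tag{2.1}$$

Hence $\iint\eta^2|v-V|^2\le C\ell$.

Choose $s=s(\delta)\le\frac14$ so that $\{v=0,\ |x|<1-s,\ t<-4s^2\}$ has measure at least $\delta|Q_1|/2$. Then $V\le C_\delta\sqrt\ell$ on a set of times $t<-4s^2$ of positive measure. By (2.1), a bound of the same form holds for all $t>-4s^2$. Thus $\|v\|_{L^1(Q_{2s})}\le C_\delta\sqrt\ell$.

By (a), $v\le C_\delta\sqrt\ell\le\ell/2$ in $Q_s$ once $\varepsilon=\varepsilon(\delta,\Lambda)$ is small. Therefore $w\ge\sqrt\varepsilon-\varepsilon$ in $Q_s$. ∎

The next lemma drives all three theorems. It is related to Caffarelli's use of the weak Harnack inequality for elliptic systems [Ca] and to the counting of scales in [CN].

**Lemma 2.** *Let $Lw\ge0$ and $\operatorname{osc}w\le M$ in $Q_{r_0}$. Let $0<\tau\le\frac14$, $r_k=\tau^kr_0$ and $m_k=\inf_{Q_{r_k}}w$. For each $\delta>0$, the number of indices $k$ with*

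$$\operatorname{Pe}(r_k)\le\Lambda\quad\text{and}\quad(w-m_k)_{r_k}>\delta$$

*is at most a constant $N=N(\delta,M,\Lambda)$.*

*Proof.* For such $k$ we have $w-m_k\ge\delta/2$ on at least a fraction $\delta/(2M)$ of $Q_{r_k}$. Apply Lemma 1(b) to $2(w-m_k)/\delta$, and fix $j$ with $4^{-j}\le s$. This gives $m_{k+j}-m_k\ge c\delta/2$. The sequence $m_k$ is nondecreasing, so $\sum_k(m_{k+j}-m_k)\le jM$. We may take $N=2jM/(c\delta)$. ∎

**Lemma 3.** *Suppose $b$ is bounded and $\operatorname{Pe}(r')\le\Lambda$ for all $r'\le r$. Let $Lw=\sigma$ be a finite signed measure in $Q_r$, and put $O(r)=(|w-(w)_r|)_r$. Then*

$$O(\lambda r)\le C\lambda^\gamma O(r)+C\lambda^{-d-2}r^{-d}|\sigma|(Q_r)\qquad(0<\lambda\le\tfrac18),\tag{2.2}$$

*where $C,\gamma>0$ depend only on $\Lambda$.*

*Proof.* Take $r=1$ and a cutoff $\chi$ that equals $1$ on $Q_{1/2}$ and vanishes near the parabolic boundary. Let $h$ be the energy solution, with zero data on that boundary, of

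$$Lh=\rho w(\partial_t\chi+b\cdot\nabla\chi)-a\nabla w\cdot\nabla\chi-\operatorname{div}(aw\nabla\chi).$$

Then $L(\chi w-h)=\chi\sigma$. Mollify in time and test with a smooth approximation of $\operatorname{sign}(\chi w-h)$. This gives $\|\chi w-h\|_{L^1}\le C|\sigma|(Q_1)$.

In $Q_{1/2}$ we have $Lh=0$, so $h$ is bounded in $Q_{1/4}$ by the classical theory. Lemma 1(a), applied to $(h-(w)_1)_\pm$, gives

$$\operatorname{osc}_{Q_{1/8}}h\le C\big(O(1)+|\sigma|(Q_1)\big).$$

Lemma 1(b), applied at successive scales to $h-\inf h$ or $\sup h-h$, gives $\operatorname{osc}_{Q_\lambda}h\le C\lambda^\gamma\operatorname{osc}_{Q_{1/8}}h$. These estimates imply (2.2). ∎

If $|\sigma|(Q_r)\le Cr^{d+\varepsilon}$ uniformly for some $\varepsilon>0$, iterating (2.2) gives a local Hölder bound for $w$. This bound involves $w$ only through its $L^1$ norm.

## 3. The incompressible system

Put

$$\Psi(r)=r^{1-d}\iint_{Q_r}\big(|u|^3+|p|^{3/2}\big).$$

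The following criterion requires no smallness of $\theta$ or $\mu$.

**Proposition 4.** *Assume (H). There is $\varepsilon_0>0$, depending only on $\nu$ and $\Lambda$, such that every suitable weak solution in $Q_R$ with*

$$\Psi(R)+R^3\|f\|_\infty<\varepsilon_0\tag{3.1}$$

*has $u\in C^{1/2}(\overline{Q_{R/2}})$. If also $\mu\in L^\infty$ and $\theta\in L^1(Q_R)$, then $\theta$ is Hölder continuous on $\overline{Q_{R/4}}$.*

We first treat a single good scale, by the compactness method of [Lin, LS]. For a parameter $\varepsilon_1\in(0,1)$ set

$$Y(r)=(|u-(u)_r|^3)_r^{1/3}+r\,(|p-[p]_r|^{3/2})_r^{2/3}+\varepsilon_1^{-1}r^2\|f\|_\infty .$$

**Lemma 5.** *There are $\tau\in(0,\frac14]$ and $\varepsilon_1\in(0,1)$, depending only on $\Lambda$, with the following property. If $r|(u)_r|\le1$ and $rY(r)\le\varepsilon_1$, then*

$$\iint_{Q_{3r/4}}|\nabla u|^2\le Cr^dY(r)^2.\tag{3.2}$$

*If moreover $(|\nu(\theta)-c|)_r\le\varepsilon_1$ for some constant $c$, then $Y(\tau r)\le\tau^{1/2}Y(r)$.*

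*Proof.* We use only the momentum equation and the first line of (1.1), regarding $\nu$ as a measurable function of $(x,t)$. By scaling we may take $r=1$. Put

$$Y=Y(1),\quad \bar u=(u)_1,\quad v=\frac{u-\bar u}Y,\quad \pi=\frac{p-[p]_1}Y,\quad g=\frac fY .$$

Then $\|v\|_3+\|\pi\|_{3/2}\le C$ and $|g|\le\varepsilon_1$. Moreover,

$$
\begin{gathered}
\partial_tv+(\bar u+Yv)\cdot\nabla v-\operatorname{div}(2\nu Dv)+\nabla\pi=g,\\
\partial_t\tfrac{|v|^2}2+\operatorname{div}\big(\tfrac{|v|^2}2(\bar u+Yv)+\pi v-2\nu(Dv)v\big)+2\nu|Dv|^2\le g\cdot v .
\end{gathered}
$$

A cutoff and Korn's inequality bound $v$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$ on $Q_{3/4}$. This proves (3.2).

Suppose that, for a fixed $\tau$, the second assertion fails along a sequence with $\varepsilon_1=1/n$. After extracting a subsequence, $Y_n\to0$, $\bar u_n\to\bar u$, $\pi_n\rightharpoonup\pi$ in $L^{3/2}$, and $\nu_n$ converges in $L^6$ to a constant $\bar\nu$. The Aubin–Lions lemma and the $L^{10/3}$ bound give $v_n\to v$ in $L^3(Q_{3/4})$. The limit solves

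$$\partial_tv+\bar u\cdot\nabla v-\bar\nu\Delta v+\nabla\pi=0,\qquad\operatorname{div}v=0 .$$

Its vorticity solves a heat equation with constant drift, so $\nabla v$ and $\nabla^2v$ are bounded in $Q_{1/4}$. Since $\pi$ is harmonic, $\partial_tv$ is bounded in $L^{3/2}_tL^\infty_x$ there. Hence $\operatorname{osc}_{Q_\tau}v\le C\tau^{2/3}$.

The pressures satisfy

$$\Delta\pi_n=\operatorname{div}\operatorname{div}\big(2(\nu_n-\bar\nu)Dv_n-Y_nv_n\otimes v_n\big)+\operatorname{div}g_n .$$

The tensor on the right tends to zero in $L^{3/2}(Q_{3/4})$, and so does $g_n$. By the Calderón–Zygmund inequality, $\pi_n=h_n+o(1)$ in $L^{3/2}(Q_{3/4})$, with $h_n$ harmonic in $x$. Interior gradient estimates give

$$\tau\,(|h_n-[h_n]_\tau|^{3/2})_\tau^{2/3}\le C\tau^{2}\tau^{-4/3}=C\tau^{2/3}.$$

The force term in $Y$ decays by the factor $\tau^2$. Altogether $\limsup Y_n(\tau)/Y_n(1)\le C_0\tau^{2/3}$ with $C_0=C_0(\Lambda)$. This is a contradiction once $C_0\tau^{2/3}<\tau^{1/2}$. ∎

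**Proof of Proposition 4.** *Velocity.* By (H), choose $M>\theta_*$ such that $|\nu(s)-\nu(M)|\le\varepsilon_1/2$ for $s\ge M$. By uniform continuity,

$$|\nu(s)-\nu(s')|\le\varepsilon_1/4+C_1|s-s'|\qquad\text{on }[\theta_*,M].$$

Put $\delta=\varepsilon_1/(4C_1)$ and take $N=N(\delta,M,\Lambda)$ from Lemma 2.

Fix $z\in Q_{R/2}$, and use cylinders centred at $z$ with radii $r_k=\tau^kR/2$. Let $m_k=\inf_{Q_{r_k}}\theta_M$. Call $k$ *good* if $(\theta_M-m_k)_{r_k}\le\delta$. For good $k$,

$$(|\nu(\theta)-\nu(m_k)|)_{r_k}\le\varepsilon_1 .$$

For every $k$, good or not, the definition of $Y$ gives

$$Y(r_{k+1})\le K\tau^{1/2}Y(r_k),\qquad|(u)_{r_{k+1}}-(u)_{r_k}|\le KY(r_k),\tag{3.3}$$

with $K=K(\tau)\ge1$. We claim that

$$Y(r_k)\le K^N\tau^{k/2}Y(r_0)\qquad\text{for all }k.\tag{3.4}$$

Assume this holds up to index $k$. Summing the second inequality in (3.3), we find for $j\le k$ that

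$$r_j\big(|(u)_{r_j}|+Y(r_j)\big)\le CK^Nr_0\big(|(u)_{r_0}|+Y(r_0)\big).$$

The right side is at most $\varepsilon_1$ if $\varepsilon_0$ is small, independently of $z$ and $k$. In particular $\operatorname{Pe}(r_j)\le1$ for $j\le k$.

Since $L\theta_M\ge0$, Lemma 2 shows that at most $N$ of these indices fail to be good. Use Lemma 5 at the good indices and (3.3) at the others. This proves (3.4) for $k+1$.

Campanato's criterion and (3.2) now give

$$u\in C^{1/2}(\overline{Q_{R/2}}),\qquad\iint_{Q_r(z)}|\nabla u|^2\le C_R\,r^{d+1}\quad(z\in Q_{R/2},\ r\le R/4).$$

*Temperature.* Since $u$ is bounded in $Q_{R/2}$, we may test the mollified momentum equation with the mollified velocity and pass to the limit. This shows that $\mathcal D=0$ there. Thus $\sigma=L\theta=S:\nabla u+\mu$ satisfies $\sigma(Q_r(z))\le Cr^{d+1}$ for $z\in Q_{R/4}$ and small $r$.

As $M'\to\infty$, the nonnegative measures $L\theta_{M'}$ converge to $\sigma$ in distributions. Hence

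$$\limsup_{M'\to\infty}(L\theta_{M'})(Q_r)\le\sigma(\overline{Q_r})\le Cr^{d+1}.$$

Apply Lemma 3 to $\theta_{M'}$ and let $M'\to\infty$. We obtain (2.2) for $\theta$, and iteration gives Hölder continuity. ∎

### Proof of Theorem B

If (3.1) holds at $z$, it also holds at slightly later points, by continuity of the integrals. Then $z$ is regular. It therefore suffices to show that $\liminf_{r\to0}\Psi(r)=0$. We use

$$\Delta p=\operatorname{div}\operatorname{div}(S-u\otimes u)+\operatorname{div}f.\tag{3.5}$$

*The case $d=2$.* Here $u\in L^4_{\rm loc}$. By (3.5), locally $p=p_1+p_2$ with $p_1\in L^2$ and $p_2$ harmonic in $x$. Thus $p_2\in L^{3/2}_tL^\infty_x$ locally. By Hölder's inequality,

$$\Psi(r)\le C\big(\|u\|_{L^4(Q_r)}^3+\|p_1\|_{L^2(Q_r)}^{3/2}+r\big)\to0.\tag{3.6}$$

*The case $d=3$.* Let $E(r)=r^{-1}\iint_{Q_r}|\nabla u|^2$. By the Vitali covering argument of [CKN], $E(r)\to0$ outside a set of zero one-dimensional parabolic measure. Fix a point where $E(r)\to0$.

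For small $r$, the first line of (1.1) gives $\sup_t r^{-1}\int_{B_{r/2}}|u|^2\le C(1+\Psi(r))$ on $Q_{r/2}$. Let $\tilde u=u-[u]_{r/2}$. The Sobolev–Poincaré inequality gives $\|\tilde u\|_3^3\le Cr^{1/2}\|\tilde u\|_2\|\nabla u\|_2^2$ on $B_{r/2}$. Therefore

$$r^{-2}\iint_{Q_{r/2}}|\tilde u|^3\le C(1+\Psi(r))^{1/2}E(r).$$

In (3.5) we may replace $u\otimes u$ by $\tilde u\otimes\tilde u$. On $B_{r/2}$, split $p$ into the Newtonian potential generated by these data and a harmonic function. Also split $u=\tilde u+[u]_{r/2}$. For $\lambda\le\frac14$ this yields

$$\Psi(\lambda r)\le C\lambda\Psi(r)+C\lambda^{-2}\Big((1+\Psi(r))^{1/2}E(r)+E(r)^{3/4}+r^{9/2}\Big).$$

The last two terms come from $S$ and $f$. Fix $\lambda$ with $C\lambda\le\frac14$. Then $\Psi(\lambda r)\le\frac12\Psi(r)+o(1)$, so $\Psi(\lambda^kr)\to0$.

*Existence.* The construction is standard (cf. [CKN, BFM]). Smooth the data, $f$ and $\mu$. Replace the transporting velocity and the arguments of $\nu,\kappa$ by mollifications retarded in time. The resulting problems are linear on successive time intervals. They have smooth solutions $(u^n,p^n,\theta^n)$ with $\theta^n\ge\theta_*$, which satisfy the analogue of (1.1) with no defect.

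On bounded time intervals, $u^n$ is bounded in the energy space, $p^n$ in $L^{5/3}$, and $\theta^n$ in $L^\infty_tL^1_x$. Testing with $\theta^n_M$ gives $\iint|\nabla\theta^n_M|^2\le CM$. The Boccardo–Gallouët estimates [BG] then bound $\theta^n$ in $L^s$ for $s<5/3$, and $\nabla\theta^n$ in $L^s$ for $s<5/4$.

By the Aubin–Lions lemma, a subsequence has $u^n\to u$ in $L^3$ and $\theta^n\to\theta$ in $L^{3/2}$. The bounded coefficients converge almost everywhere. By lower semicontinuity, the dissipation converges as a measure to $S:\nabla u+\mathcal D$ with $\mathcal D\ge0$. Every other term in the momentum equation and in (1.1) passes to the limit. The energy identity and weak continuity of $u$ exclude a defect at $t=0$, so the initial data are attained. ∎

### Proof of Theorem A

Suppose the maximal existence time $T$ is finite. The minimum principle gives $\theta\ge\theta_*$. On $\mathbb T^2\times(0,T)$, the energy estimates and (3.5) give $u\in L^4$, $\theta\in L^1$ and, for the mean-zero pressure, $p\in L^2$.

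By (3.6), Proposition 4 applies at every point $(x,T)$. Hence $U=(u,\theta)$ is Hölder continuous on $\mathbb T^2\times[0,T]$.

Fix $m\ge1$. Apply the Gagliardo–Nirenberg inequality to the difference between $U$ and a spatial mollification of $U$, which is uniformly small. For every $\varepsilon>0$ and $1\le k\le m$ we get

$$\|\nabla^kU\|_{2(m+1)/k}\le\big(\varepsilon\|\nabla^{m+1}U\|_2+C_\varepsilon\big)^{k/(m+1)} .$$

Consequently, each product $\Pi=\prod_i\nabla^{k_i}U$ with $1\le k_i\le m$ and $\sum k_i\le m+1$ satisfies $\|\Pi\|_2\le C\varepsilon\|\nabla^{m+1}U\|_2+C_\varepsilon$.

Differentiate (I) $m$ times, test with $\nabla^mU$, and integrate by parts once. The pressure drops out, and Korn's inequality gives

$$\frac d{dt}\|\nabla^mU\|_2^2+c\|\nabla^{m+1}U\|_2^2\le C\|\nabla^{m+1}U\|_2\Big(1+\sum_\Pi\|\Pi\|_2\Big).$$

For small $\varepsilon$ the right side is absorbed, up to a constant. All Sobolev norms of $U$ therefore stay bounded up to $T$. The local theory continues the solution, a contradiction. ∎

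## 4. Proof of Theorem C

Constants may now depend on the solution, but they are uniform on $[0,T)$. The operator $L$ has $b=u$ and $a=\kappa(\theta)$, and $\Lambda$ is chosen to fit the assumed bounds. We use cylinders $Q_r(z)$ with $z\in\mathbb T^3\times[T/2,T)$ and $r$ small.

### Step 1. The velocity is bounded in $L^4$

We use the pointwise identity

$$2|D^0u|^2=|\nabla u|^2+\tfrac13(\operatorname{div}u)^2+\operatorname{div}\Big(2(D^0u)u-\tfrac13u\operatorname{div}u-\tfrac12\nabla|u|^2\Big).$$

Integrating it gives Korn's inequality $\int|\nabla u|^2\le2\int|D^0u|^2$. Now multiply it by $\varphi=|u|^2$ and put $J=\int|u|^2|\nabla u|^2$. We obtain

$$2\int\varphi|D^0u|^2=J+\int\Big(\tfrac13\varphi(\operatorname{div}u)^2+\tfrac12|\nabla\varphi|^2+\tfrac13(\operatorname{div}u)\,u\cdot\nabla\varphi-2\nabla\varphi\cdot(D^0u)u\Big).$$

Young's inequality yields

$$J\le6\int|u|^2|D^0u|^2.\tag{4.1}$$

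Testing the momentum equation with $u$ gives $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$. Testing the temperature equation with $\theta$ then gives $\nabla\theta\in L^2_{t,x}$. Next, in the spirit of [FWZ], we compute

$$
\begin{aligned}
\frac d{dt}\int\rho\theta|u|^2&=\int|u|^2(S:\nabla u-q\operatorname{div}u)-\int\kappa\nabla\theta\cdot\nabla|u|^2-2\int(S-PI):\nabla(\theta u)\\
&\ge cJ-C\int\big(1+|\nabla u|^2+|\nabla\theta|^2\big),
\end{aligned}
$$

using (4.1). Hence $J\in L^1(0,T)$. Finally,

$$\frac d{dt}\int\rho|u|^4=-4\int(S-PI):\nabla(|u|^2u)\le C(1+J).$$

We conclude that

$$u\in L^\infty_tL^4_x,\qquad\operatorname{Pe}(r)\le Cr^{1/4}.\tag{4.2}$$

### Step 2. The temperature has boundedly many bad scales

Both $V=u$ and $V=\theta$ solve an equation of the form

$$\rho\dot V-\operatorname{div}(A(\theta)\nabla V)=\operatorname{div}F+g .$$

For $u$ we have $(F,g)=(-PI,0)$. For $\theta$ we have $(F,g)=(0,\,S:\nabla u-q\operatorname{div}u)$. In both cases $A$ is bounded, symmetric and nonnegative. It satisfies $\int A\nabla\psi:\nabla\psi\ge c\int|\nabla\psi|^2$ for periodic or compactly supported $\psi$.

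Put $\tilde V=V-(V)_r$ and, in this section, $Y(r)=(|\tilde V|^2)_r^{1/2}$. Test the equation with $\chi^2\tilde V$, where $\chi$ is a cutoff for $Q_r$. By (4.2), the drift term at each time is at most $Cr^{-3/4}\|\tilde V\|_{L^2(B_r)}\|\nabla(\chi\tilde V)\|_2$. The function $\tilde V$ is bounded in the case where $g$ is present. Therefore, with the supremum taken over the times of $Q_{r/2}$,

$$\sup_t\int_{B_{r/2}}|\tilde V|^2+\iint_{Q_{r/2}}|\nabla V|^2\le Cr^3\big(Y(r)^2+r^2\big)+C\iint_{Q_r}|g|.\tag{4.3}$$

For $V=u$, (4.2) gives $Y(r)\le Cr^{-3/4}$. Then (4.3) and the Cauchy–Schwarz inequality give $\iint_{Q_r}|\nabla u|\le Cr^{3+1/4}$.

Let $\phi$ solve $L\phi=q\operatorname{div}u$ with $\phi(0)=0$. It is bounded in $L^\infty_tL^1_x$. By Lemma 3, it is bounded and uniformly Hölder continuous on $\mathbb T^3\times[0,T)$. Moreover,

$$L(\theta+\phi)=S:\nabla u\ge0 .$$

Apply Lemma 2 to $\theta+\phi$, and note that $\phi$ has small oscillation on small cylinders. We obtain the following statement.

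$(*)$ *For every $\varepsilon>0$ there are $N$ and $r_0\le\varepsilon$ such that, for every $z$ and every $\tau\le\frac14$, all but $N$ of the radii $r=\tau^kr_0$ satisfy $\inf_c(|\theta-c|)_r\le\varepsilon$.*

### Step 3. Hölder continuity

Suppose that $\iint_{Q_r}|g|\le Cr^4$ for all our cylinders. Set $Z(r)=\max\{Y(r),\varepsilon^{-1}r^{1/2}\}$.

**Claim.** There are $\tau\le\frac14$ and $\varepsilon>0$ such that $r\le\varepsilon$ and $\inf_c(|\theta-c|)_r\le\varepsilon$ imply $Z(\tau r)\le\tau^{1/2}Z(r)$.

Suppose the claim fails for a fixed $\tau$ and $\varepsilon=1/n$, on cylinders of radii $r_n$. Then $Y(\tau r_n)>\tau^{1/2}Z(r_n)$. Rescale these cylinders to $Q_1$ and put $V_n=\tilde V/Z(r_n)$.

By (4.3), $V_n$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$ on $Q_{1/2}$. The rescaled drift tends to zero in $L^\infty_tL^4_x$. The rescaled terms $F$ and $g$ tend to zero in $L^\infty$ and $L^1$, respectively. Along a subsequence, $V_n\rightharpoonup\bar V$, $\rho_n\rightharpoonup\bar\rho$ weakly-$*$, and $A(\theta_n)$ converges in measure to a constant $\bar A=A(\bar\theta)$. The continuity equation gives $\bar\rho=\bar\rho(x)$.

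We use the following case of [Li, Lemma 5.1]. If $a_n\rightharpoonup a$ in $L^2$, $\partial_ta_n$ is bounded in $L^1_tW^{-1,1}_x$, and $b_n\rightharpoonup b$ in $L^2_tH^1_x$, then $a_nb_n\to ab$ in distributions.

Apply this first to the pair $(\rho_n,V_n)$ and then to $(\rho_nV_n,V_n)$. It follows that $\rho_n|V_n-\bar V|^2\to0$ in distributions. Together with the $L^{10/3}$ bound, this gives $V_n\to\bar V$ in $L^2(Q_{1/2})$. The limit solves

$$\bar\rho(x)\,\partial_t\bar V=\operatorname{div}(\bar A\nabla\bar V).$$

Although $\bar\rho$ is only measurable, $\bar V$ is Lipschitz in $Q_{1/4}$. To see this, note that the equation commutes with mollification and differentiation in time. Testing with $\chi^2\partial_t\bar V$ bounds $\partial_t\bar V$ locally in $L^2$ in terms of $\nabla\bar V$. Alternating this with Caccioppoli's inequality bounds every $\partial_t^j\bar V$ locally in $L^2_tH^1_x$, hence in $L^\infty_tH^1_x\subset L^\infty_tL^6_x$. The spatial operator is a constant-coefficient Lamé or Laplace operator. Elliptic regularity therefore bounds $\bar V$ and $\partial_t\bar V$ in $L^\infty_tW^{2,6}_x$ on $Q_{1/4}$, which gives the Lipschitz bound.

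Consequently $\lim Y(\tau r_n)/Z(r_n)\le C_0\tau$, with $C_0$ independent of $\tau$. Choosing $C_0\tau<\tau^{1/2}$ proves the claim.

We always have $Z(\tau r)\le K\tau^{1/2}Z(r)$ for some $K=K(\tau)\ge1$. The claim and $(*)$ thus give

$$Z(\tau^kr_0)\le K^N\tau^{k/2}Z(r_0).$$

So $V\in C^{1/2}$, and (4.3) gives $\iint_{Q_r}|\nabla V|^2\le Cr^4$.

Apply this first to $V=u$, where $g=0$. The resulting bound on $\nabla u$ verifies the hypothesis on $g$ for $V=\theta$. Hence

$$U=(u,\theta)\in C^{1/2}(\mathbb T^3\times[0,T]).\tag{4.4}$$

### Step 4. An elliptic estimate

The remaining steps adapt the effective-flux and material-derivative estimates of Hoff [Ho] and the velocity decomposition of [SWZ]. Put

$$G=1+|\nabla U|,\qquad\beta=\tfrac43\nu+\zeta,\qquad\Phi=\beta\operatorname{div}u-P,\qquad\Omega=\nu\operatorname{curl}u .$$

Then $\rho\dot u=\nabla\Phi-\operatorname{curl}\Omega+O(G^2)$ and $\operatorname{div}\Omega=O(G^2)$. Also $\kappa\Delta\theta=\rho\dot\theta+O(G^2)$.

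Let $\xi=\nabla\Delta^{-1}(P/\beta)$, where $\Delta^{-1}$ acts on the mean-free part, and let $v=u-\xi$. Then $\xi\in L^\infty_tW^{1,s}_x$ for every $s<\infty$. Furthermore, $\nabla\operatorname{div}v=\nabla(\Phi/\beta)$ and $\operatorname{curl}v=\Omega/\nu$. The Calderón–Zygmund inequality gives, for $s\in\{2,6\}$,

$$\|\nabla^2v\|_s+\|\nabla^2\theta\|_s\le C\big(\|\dot U\|_s+\|G\|_{2s}^2\big).$$

Let $\mathcal M$ be the spatial maximal function. Comparing $\nabla h$ with its mollification at scale $r$ gives

$$|\nabla h|\le C\big(r^{-1/2}\|h\|_{C^{1/2}}+r\,\mathcal M(\nabla^2h)\big).$$

Optimizing in $r$ yields $\|\nabla h\|_{3s}^3\le C\|h\|_{C^{1/2}}^2\|\nabla^2h\|_s$. By (4.4), $v$ and $\theta$ are bounded in $C^{1/2}_x$. Apply the inequality to both and absorb $\|G\|_{2s}^2$. This gives

$$\|G\|_{3s}^3+\|\nabla^2v\|_s+\|\nabla^2\theta\|_s\le C\big(1+\|\dot U\|_s\big),\qquad s\in\{2,6\}.\tag{4.5}$$

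### Step 5. Material derivatives

We have $\nabla\dot U=(\nabla U)^{\textstyle\cdot}+O(G^2)$ and $\dot P,\dot q=O(G+|\dot\theta|)$. Define

$$\mathcal E=\int\big(\tfrac12S:\nabla u+\tfrac12\kappa|\nabla\theta|^2-P\operatorname{div}u\big).$$

By Korn's inequality, $\mathcal E\ge-C$. Testing the equations for $u$ and $\theta$ with $\dot u$ and $\dot\theta$ gives

$$\mathcal E'+\int\rho|\dot U|^2\le C\int\big(G^3+G^2|\dot\theta|\big).$$

By Young's inequality and (4.5),

$$\mathcal E'+c\|\dot U\|_2^2\le C\|G\|_4^4\le C(1+\|\dot U\|_2)^{4/3}.$$

Hence $\dot U\in L^2_{t,x}$, and (4.5) gives $G\in L^6_{t,x}$.

Now apply the operator $\mathcal Th=\partial_th+\operatorname{div}(hu)$ to both equations. It satisfies

$$\mathcal T(\rho h)=\rho\dot h,\qquad\mathcal T\partial_jh=\partial_j(\dot h+h\operatorname{div}u)-\operatorname{div}(h\,\partial_ju).$$

We obtain

$$
\begin{aligned}
\rho\ddot u&=\operatorname{div}\big(A\nabla\dot u+O(G^2+G|\dot\theta|)\big),\\
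\rho\ddot\theta&=\operatorname{div}\big(\kappa\nabla\dot\theta+O(G^2+G|\dot\theta|)\big)+O\big(G|\nabla\dot u|+G^3+G^2|\dot\theta|\big).
\end{aligned}
$$

Test with $\dot U$ and use $\|\dot U\|_3^2\le C\|\dot U\|_2\|\dot U\|_{H^1}$. This gives

$$
\begin{aligned}
\frac d{dt}\int\rho|\dot U|^2+c\|\nabla\dot U\|_2^2&\le C\int\big(G^4+G^2|\dot U|^2\big)\\
&\le\frac c2\|\nabla\dot U\|_2^2+C\|G\|_6^4\big(1+\|\dot U\|_2^2\big).
\end{aligned}
$$

Since $\|G\|_6^4\in L^1(0,T)$, Gronwall's lemma gives $\dot U\in L^\infty_tL^2_x\cap L^2_tH^1_x$. By (4.5),

$$\nabla U\in L^\infty_tL^6_x,\qquad v,\theta\in L^2_tW^{2,6}_x.\tag{4.6}$$

### Step 6. The density and higher derivatives

Let $y=e+\|\nabla\rho\|_6$. The continuity equation gives $y'\le C\|\nabla u\|_\infty y+C\|\nabla^2u\|_6$. By (4.6) and the logarithmic estimate for singular integrals, $\|\nabla^2\xi\|_6\le Cy$ and $\|\nabla\xi\|_\infty\le C\log y$. Thus

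$$y'\le C(1+\|v\|_{W^{2,6}})\,y\log y .$$

So $y$ is bounded. With $W=(\rho,U)$, we now have $\nabla W\in L^\infty_tL^6_x$ and $\nabla U\in L^2_tL^\infty_x$.

Write the equations for $U$ as

$$\partial_tU-\operatorname{div}(\rho^{-1}A\nabla U)=B_1(W)\nabla W+B_2(W)[\nabla W,\nabla U],$$

with smooth $B_1,B_2$. Perform the $H^m$ energy estimate for $m\ge2$, integrating by parts once. Each error is bounded by $\|U\|_{H^{m+1}}$ times either $\|h\|_{H^{m-1}}$ or $\|\nabla^ih\,\nabla^{j+1}U\|_2$. Here $h$ has the form $B(W)\nabla W$ and $i+j\le m-1$.

We have $\|h\|_6\le C$, and Moser's composition estimate gives $\|h\|_{H^{m-1}}\le C(1+\|W\|_{H^m})$. The Gagliardo–Nirenberg inequalities give

$$\|\nabla^ih\,\nabla^{j+1}U\|_2\le C\big(\|h\|_6\|U\|_{W^{m,3}}+\|h\|_{H^{m-1}}\|\nabla U\|_\infty\big)$$

and $\|U\|_{W^{m,3}}\le\varepsilon\|U\|_{H^{m+1}}+C_\varepsilon\|U\|_{H^m}$. The continuity equation gives

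$$\frac d{dt}\|\rho\|_{H^m}^2\le C\|\nabla u\|_\infty\|\rho\|_{H^m}^2+C\|u\|_{H^{m+1}}\|\rho\|_{H^m}.$$

Adding these estimates and absorbing the highest derivatives of $U$ into the dissipation, we find

$$\frac d{dt}\|W\|_{H^m}^2\le C\big(1+\|\nabla U\|_\infty^2\big)\big(1+\|W\|_{H^m}^2\big).$$

All Sobolev norms stay bounded up to $T$, and the local theory continues the solution. ∎
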